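# Hodge Decomposition and Laplacian Solvers for Simplicial Complexes with Bounded Torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $n^{1+o(1)}$ time algorithm for solving $L_dx=b$, and for computing the Hodge decomposition, on every simplicial complex whose relative homology has torsion of bounded exponent. The dimension and the Betti numbers are arbitrary, and no embedding or collapsing sequence is needed. The same algorithm solves weighted least squares for every integer matrix with bounded subdeterminants. It also lets us replace the embedding in the solver of Black and Nayyeri [ICALP 2022] by a bound on the torsion of subcomplexes. The main ingredient is an almost-linear time version of Gaussian elimination that works for every proper minor-closed class of matroids over a prime field.

## 1 Introduction

Let $K$ be a simplicial complex with boundary maps $\partial_d$. Its $d$th Laplacian is
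$$L_d=\partial_d^T\partial_d+\partial_{d+1}\partial_{d+1}^T .$$
For $d=0$ this is the graph Laplacian, whose linear systems can be solved in nearly-linear time [22]. Such solvers also exist for matrices $AA^T$ in which $A$ has two nonzero entries per column [7]. In contrast, systems in $L_1$ are as hard as general sparse linear systems [10], for which the best known running time is roughly quadratic [17].

Fast solvers in higher dimensions have relied on geometry. Cohen et al. [6] solve systems in $L_1$ for collapsible complexes in $\mathbb R^3$. Black et al. [3] allow subcomplexes with trivial first homology. Black and Nayyeri [4] allow all subcomplexes, at a cost cubic in the first Betti number. Ding and Zhang [11] obtain time $n^{8/5}$, up to logarithms, for certain well-shaped meshes. Black and Nayyeri ask which other classes of complexes have fast solvers.

We answer with a purely algebraic condition that applies in every dimension: bounded torsion. Dey, Hirani and Krishnamoorthy [9] showed that a boundary matrix is totally unimodular exactly when there is no relative torsion. In that case Seymour's theorem [20] decomposes the matrix into graphic pieces, cographic pieces and pieces of constant size. Once torsion is allowed, Seymour's theorem no longer applies. Our algorithm computes no such decomposition, and it accesses the boundary matrix only through matrix-vector products.

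### 1.1 Our Results

We say that $K$ has **$d$-torsion bounded by $q$** if multiplication by $q$ annihilates the torsion subgroup of $H_d(L,L_0;\mathbb Z)$ for all subcomplexes $L_0\subseteq L\subseteq K$. This bounds the exponent of the torsion, and its order may be exponential. Every complex has $0$-torsion bounded by $1$. Every $(d+1)$-dimensional pseudomanifold has $d$-torsion bounded by $2$.

For inputs of size $n$, we write $\widehat O(x)$ for $x\cdot 2^{O(\sqrt{\log n\log\log n})}$. Running times count arithmetic operations. All algorithms are randomized and succeed with high probability. Throughout, $0<\varepsilon<1/2$.

**Theorem 1.** *Fix $q$. Let $K$ be a complex with $n$ simplices whose $(d-1)$-torsion and $d$-torsion are bounded by $q$. In $\widehat O(n)$ time we can construct symmetric operators satisfying*
$$(1-\varepsilon)L_d^+\preceq \mathit{Solver}\preceq L_d^+,$$
$$(1-\varepsilon)\Pi_{bd}\preceq\widetilde\Pi_{bd}\preceq\Pi_{bd},\qquad (1-\varepsilon)\Pi_{cbd}\preceq\widetilde\Pi_{cbd}\preceq\Pi_{cbd},\qquad \|\widetilde\Pi_{hr}-\Pi_{hr}\|\le\varepsilon .$$
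*Here $\Pi_{bd},\Pi_{cbd},\Pi_{hr}$ project onto the boundary, coboundary and harmonic $d$-chains. Each operator can be applied in $\widehat O(n\log(1/\varepsilon))$ time.*

Theorem 1 is a special case of a statement about matrices. Call a real matrix **$q$-regular** if it, and every matrix obtained from it by pivoting, has entries in $\frac1q\mathbb Z$ (compare [2]). An integer matrix whose subdeterminants are at most $\Delta$ in absolute value is $\Delta!$-regular.

**Theorem 2.** *Fix $q$. Let $A$ be $q$-regular, with $n$ rows and columns in total. Suppose a product of $A$ or $A^T$ with a vector takes time $m\ge n$. Let $B=D_1AD_2$, where $D_1,D_2$ are positive diagonal matrices. After $\widehat O(m)$ preprocessing time, we can apply*

1. *a symmetric operator between $(1-\varepsilon)\Pi_{\operatorname{im}B}$ and $\Pi_{\operatorname{im}B}$, in time $\widehat O(n\log(1/\varepsilon))$;*
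2. *a symmetric operator between $(1-\varepsilon)(BB^T)^+$ and $(BB^T)^+$, in time $\widehat O(n\log(w/\varepsilon))$, where $w$ is the product of the condition numbers of $D_1$ and $D_2$.*

In particular, Theorem 1 extends to weighted complexes.

A complex in $\mathbb R^3$ need not have bounded relative $1$-torsion. However, by Alexander duality, the first homology of each of its subcomplexes is torsion-free. This consequence of the embedding is enough for a fast solver.

**Theorem 3.** *Fix $q$. Let $X$ be a collapsible complex with $n$ simplices and a known collapsing sequence. Suppose $q$ annihilates the torsion of $H_1(Y;\mathbb Z)$ for every subcomplex $Y\subseteq X$. Let $K\subseteq X$ have first Betti number $\beta$, and let $\lambda_{\min}\le1$ be a lower bound on the nonzero eigenvalues of its up-Laplacian $\partial_2\partial_2^T$. Then the operators of Theorem 1, for $K$ and $d=1$, can be constructed and applied in time $\widehat O\big((\beta+1)^2\,n\log\frac1{\lambda_{\min}\varepsilon}\big)$.*

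These theorems rest on an exact algorithm. Call a class of matrices **tame** if it is one of the following:

- the $q$-regular real matrices, for a fixed $q$;
- the matrices $A$ over a fixed prime field $\mathbb F_p$ whose matroid $M(A)$ excludes a fixed self-dual $\mathbb F_p$-representable minor $M_0$.

Self-duality loses no generality, since $M_0$ can be replaced by $M_0\oplus M_0^*$.

**Theorem 4.** *Let $A$ belong to a fixed tame class, with $n$ and $m$ as in Theorem 2. In $\widehat O(m)$ time we can find a maximal nonsingular submatrix $A[I,J]$, together with linear straight-line programs of size $\widehat O(n)$ for $A$ and for $A[I,J]^{-1}$.*

This is a dichotomy for minor-closed classes over $\mathbb F_p$: if no minor is excluded, counting shows that programs of size $\Omega(n^2/\log n)$ are needed. Theorem 4 also gives the $d$th persistence barcode of any filtration of a complex as in Theorem 1 in $\widehat O(n)$ time (Corollary 13).

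The structural fact behind Theorem 4 is the following.

**Lemma 5.** *Every tame class has a constant $c$ with this property. Let $A$ be in the class, let $I,R$ be sets of rows, and let $J,C$ be sets of columns. If the rows of $A[R,J]$ are distinct and the columns of $A[I,C]$ are distinct, then*
$$\operatorname{rank}A[R,C]\le c\,(|I|+|J|+1).$$

Our running times are almost-linear, whereas the solvers in [3, 4, 6] have polylogarithmic overhead in $n$. The constants also grow very quickly with $q$, so the results are asymptotic.

### 1.2 Paper organization

Section 2 collects definitions and the known results that we use. Section 3 explains the algorithm and the origins of its ideas. The proofs are in Appendices A–D, in order of dependence.

## 2 Background

### 2.1 Linear Algebra

**Pivots, tableaux, skeletons.** The rows and columns of a matrix carry distinct labels. If $A_{11}=A[I,J]$ is nonsingular, the **pivot** on it is
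$$\begin{pmatrix}A_{11}&A_{12}\\A_{21}&A_{22}\end{pmatrix}\mapsto\begin{pmatrix}A_{11}^{-1}&A_{11}^{-1}A_{12}\\-A_{21}A_{11}^{-1}&A_{22}-A_{21}A_{11}^{-1}A_{12}\end{pmatrix},\tag{1}$$
where the labels $I$ and $J$ trade places. The matrices obtained in this way, including $A$, are the **tableaux** of $A$. They all define the same space
$$V(A)=\ker[\mathrm{Id}\mid A]=\{(-Ax,x)\},$$
whose coordinates are indexed by the labels. We have $V(A)^\perp=V(-A^T)$. Tame classes are closed under pivots, transposition and taking submatrices.

A **program** for $A$ is a linear straight-line program computing $x\mapsto Ax$. Reversing it gives a program of comparable size for $A^T$. A **skeleton** of $A$ is a maximal nonsingular submatrix $A[I,J]$ together with a program for its inverse. It satisfies
$$A=A[:,J]\;A[I,J]^{-1}A[I,:].\tag{2}$$

**Fingerprints.** A nonzero vector has nonzero inner product with a random $0/1$ vector with probability at least $1/2$. Hence $O(\log n)$ matrix-vector products reveal which rows of a given submatrix are zero and which are equal. The same holds for columns.

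**Projections, leverage scores.** We write $\Pi_V$ for the orthogonal projection onto $V\subseteq\mathbb R^E$, $A^+$ for the pseudoinverse, and $\preceq$ for the Loewner order. The **leverage scores** of $V$ are the diagonal entries $\tau_e$ of $\Pi_V$. They sum to $\dim V$. The next fact follows from the matrix Chernoff bound [21, 23].

**Fact 1.** *Let $|E|\le N$ and $p_e\ge\min(1,c_0\tau_e\log N)$, for a large constant $c_0$. Keep each coordinate $e$ independently with probability $p_e$, and multiply it by $p_e^{-1/2}$. With high probability in $N$, this changes the norm of every vector of $V$ by a factor of at most $2$.*

### 2.2 Matroids

**Minors, connectivity.** See [19] for the standard notions. Let $M(A)$ be the column matroid of $[\mathrm{Id}\mid A]$, whose elements are the labels of $A$. Its dual is $M(A^T)$. Its minors are the matroids of the submatrices of the tableaux of $A$.

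The connectivity function of a matroid on $E$ is $\lambda(Z)=r(Z)+r(E\setminus Z)-r(E)$. It is submodular and invariant under duality. Deleting or contracting one element lowers it by $0$ or $1$. In a represented matroid it equals $\dim(\operatorname{span}Z\cap\operatorname{span}(E\setminus Z))$. In $M(A)$,
$$\lambda(Z)=\operatorname{rank}A[\text{rows}\cap Z,\ \text{columns}\setminus Z]+\operatorname{rank}A[\text{rows}\setminus Z,\ \text{columns}\cap Z].\tag{3}$$

**Fact 2** (Geelen and Whittle [14]). *For every $p$ and $h$ there is a $\gamma$ such that a simple $\mathbb F_p$-representable matroid of rank $r$ with no $M(K_h)$ minor has at most $\gamma r$ elements.*

**Fact 3** (Tutte's linking theorem, see [19]). *For disjoint $X,Y\subseteq E$, the minimum of $\lambda(Z)$ over $X\subseteq Z\subseteq E\setminus Y$ equals the maximum of $\lambda_{M'}(X)$ over minors $M'$ with ground set $X\cup Y$.*

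**Fact 4** (see [19]). *Over any field, every representation of a graphic matroid is the one with vectors $e_u-e_v$, up to scaling the vectors and changing coordinates.*

### 2.3 Topology

**Hodge decomposition.** The real $d$-chains decompose orthogonally as $\operatorname{im}\partial_{d+1}\oplus\operatorname{im}\partial_d^T\oplus\ker L_d$. The summands are the boundary, coboundary and harmonic spaces. Consequently,
$$L_d^+=(\partial_{d+1}\partial_{d+1}^T)^++(\partial_d^T\partial_d)^+.\tag{4}$$

**Collapsibility.** A collapse removes a simplex together with a facet that lies in no other simplex. A collapsing sequence reduces a complex to a vertex by collapses.

## 3 Overview

### 3.1 Sparse plus low rank

Sample a few rows $I$ and columns $J$ of a tame matrix. Rows that agree on $J$ are nearly equal, and so are columns that agree on $I$. Up to sparse corrections, the matrix is therefore determined by one row and one column from each class. Lemma 5 says that these representatives form a matrix of low rank.

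To prove the lemma, we show that many distinct columns give a clique minor and that many distinct rows give the dual of a clique minor. If a separation of small order lies between the two, we split the matrix and use induction. Otherwise the clique lets us add rows, and its dual lets us add columns. These operations produce every small matrix, which is impossible in a tame class.

That a clique and a dual clique cannot be well connected is what the structure theory announced by Geelen, Gerards and Whittle [12] would suggest. We do not use that theory. Our way of keeping a clique minor attached to the rest of a matroid is in the spirit of [13]. Fact 2 was used to find nearly equal vectors in [8].

### 3.2 Elimination

Pivots destroy sparsity but preserve tameness. After each block of pivots, we use the structure above to learn a short program for the new tableau from matrix-vector products. This prevents the cost of a product from growing as elimination proceeds.

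Using similar rows for fast multiplication goes back to spanning trees of low crossing number; see [1]. Recovering a matrix from products is familiar for hierarchical matrices [15], where the block structure is known in advance. We locate skeletons by sampling in the manner of Clarkson [5].

### 3.3 Projection operators

We follow the recursive preconditioning scheme of Spielman and Teng [22], with a substitute for low-stretch trees. Multiplying a suitable set of coordinates by $k$ pushes nearly all leverage scores close to $0$ or $1$. Sampling the space, and then its orthogonal complement, leaves a minor on about $n/k$ coordinates. Elimination gives a short program for this minor. About $k$ recursive calls undo the scaling, so each level of the recursion loses only logarithmic factors.

Jambulapati and Sidford [16] proved that preconditioners with this tradeoff exist for arbitrary matrices. Lemma 15 lets us construct them with few solver calls.

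## A The Rank Bound

We work over $\mathbb F_p$ and fix an $\mathbb F_p$-representable matroid $M_0$. For a graph $H$, an **$H$-pair** is a represented matroid $P$ with a partition $(X,Y)$ of its elements such that $P|X\cong M(H)$ and $P^*|Y\cong M(H)$. Its **order** is $\lambda_P(X)$.

### A.1 Pairs of large order

**Lemma 6.** *There are integers $g>t\ge1$ such that $M_0$ is a minor of every $K_h$-pair of order at least $t$, for any $h$, and of every $K_{g,g}$-pair of order exactly $t$.*

*Proof.* Consider a $K_h$-pair. Take the basis consisting of a spanning star in $X$ and the complement of a spanning star in $Y$. By Fact 4, after scaling, the tableau is
$$\begin{pmatrix}G&U\\U^T&0\end{pmatrix},$$
where $U$ has columns $e_i-e_{i'}$ for $i<i'$. By (3), the order is $\operatorname{rank}G$.

Pivot on the entry of column $e_i-e_{i'}$ in row $i$. Then delete the pivot row and all columns of $U$ that involved $i$. The result has the same form, with rows $i$ and $i'$ of $G$ replaced by their sum. We call this *merging*. Columns of $G$ can be merged symmetrically, and rows or columns of $G$ can be discarded.

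We first make $G$ diagonal. Pass to a nonsingular $t\times t$ submatrix with a nonzero top left entry. Merge the rows other than the first in groups of $p$ with equal first entries, and discard the fewer than $p^2$ leftover rows. The merged rows are independent and vanish in the first column. Keep the first column and a set of columns on which the merged rows form a nonsingular matrix. Merge the latter columns in groups of $p$ with equal first entries, again discarding the leftovers.

We now have the direct sum of a nonzero scalar and a matrix of rank at least $t/p^2-O(p)$. For large $t$, repeating this gives an arbitrarily large nonsingular diagonal matrix. Keeping only its most frequent diagonal entry $\alpha$ gives a large matrix $\alpha\,\mathrm{Id}$.

Let $M_0$ be a minor of $M(A_0)$, where $A_0$ is square. Write each entry of $A_0$ as an integer $a_{ij}\in\{1,\dots,p\}$. Assign $a_{ij}$ distinct diagonal positions to each pair $(i,j)$, and discard the remaining positions. Merging the rows with the same $i$ and the columns with the same $j$ gives $\alpha A_0$. This proves the first claim.

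Now consider a $K_{g,g}$-pair $P$ of order $t$. Represent each edge $uv\in X$ by $e_u-e_v$. Write a basis of $\Gamma=\operatorname{span}X\cap\operatorname{span}Y$ as the $t$ columns of a matrix with one row per vertex, and choose $t$ vertices with independent rows.

There are at most $p^t$ different rows. So for large $g$ we can extend the chosen vertices to disjoint sets, adding to each one $p$ left vertices with equal rows and $p$ right vertices with equal rows. These $t$ sets and the set of remaining vertices are connected and pairwise adjacent.

Contract a spanning tree of each set. This sums the coordinates within each set. The added rows cancel, so the contraction is injective on $\Gamma$ and the order remains $t$. After deleting loops and parallel edges, the restriction to $X$ is $M(K_{t+1})$, while $P/X=(P^*|Y)^*$ is unchanged. Doing the same in the dual gives a $K_{t+1}$-pair of order $t$. ∎

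### A.2 Finding a pair

By Fact 2 there is a constant $\gamma_h$ with the following property. If a block $U=A[I,C]$ has more than $\gamma_h|I|+1$ distinct columns, then contracting an independent set $C_0$ in its column matroid leaves a copy $X\subseteq C$ of $M(K_h)$.

Let $X_0$ be a spanning star of $X$, and pivot $A$ on a nonsingular submatrix $U[I_0,C_0\cup X_0]$. Rows $X_0$ and columns $X\setminus X_0$ then form a tableau for $M(K_h)$. We call this *extracting* $K_h$ from $U$.

**Lemma 7.** *For every $h$ there is a $c'$ such that the following holds. Let $I,R,J,C$ be disjoint and as in Lemma 5, and let $s=|I|+|J|\ge1$. If $|R|,|C|>c's$, then $M(A)$ has a $K_h$-pair minor with $X\subseteq C$ and $Y\subseteq R$.*

*Proof.* Extract $K_{h'}$ from $A[I,C]$, for a constant $h'$ much larger than $h$. Keep only the rows $X_0\cup R$, the columns $C'=X\setminus X_0$, and the columns $J'=J\cup I_0$. By (1), the old entries of a row of $R$ on $J$ are determined by its new entries on $J'$. So the rows of $R$ are distinct on $J'$, and $|J'|\le s$.

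Keep only the rows of $R$ whose restriction to $C'$ is the most frequent one, say $\sigma$. This loses a factor of at most $p^{|C'|}$, which is a constant.

If $\sigma\ne0$, pivot on a nonzero entry of $A[R,C']$, and delete the pivot row and column. This subtracts the pivot row from every other row of $R$. Those rows now vanish on $C'$ and remain distinct on $J'$. Columns of $C'$ with equal entries in $\sigma$ all change by the same vector, so they remain distinct on $X_0$.

In either case we now have $A[R,C']=0$. The block $A[X_0,C']$ has $h'-1$ rows and at least $\big(\binom{h'-1}2-1\big)/p$ distinct columns. For large $h'$ we can extract $K_h$ from it. For large $c'$ we can also extract $K_h$ from $A[R,J']^T$.

By (1), each extraction preserves the zero block and leaves the other block unchanged. Keeping only the labels of the two cliques gives the pair. ∎

### A.3 Linking the two sides

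The pair from Lemma 7 may have small order. The next lemma recovers the order from the connectivity of the original matroid. Say that a set $Z$ **splits** a pair $(X,Y)$ if it contains more than half of $X$ and less than half of $Y$.

**Lemma 8.** *Let $t$ be as in Lemma 6, and let $h$ be sufficiently large. Suppose $M$ has a $K_h$-pair minor $P$, and every set that splits it has $\lambda_M\ge t$. Then $M_0$ is a minor of $M$.*

*Proof.* Take $M$ to be minor-minimal subject to the hypotheses, and let $E$ be its ground set. If $M=P$, apply Lemma 6. So assume $M\ne P$.

Of two complementary edge sets of $K_h$, one is connected and spanning, and then $\lambda$ equals the rank of the other. Therefore:

$(*)$ If $\lambda_M(Z)\le t$, then one of $X\cap Z$ and $X\setminus Z$ has at most $t^2$ elements. The same holds for $Y$.

*Tight sets.* Call a splitting set *tight* if it has $\lambda_M=t$. By $(*)$, the union and intersection of two tight sets are splitting. By submodularity they are tight.

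Let $e\notin X\cup Y$. We can delete or contract $e$ while keeping $P$ as a minor. By minimality, the resulting matroid has a splitting set $Z$ with $\lambda<t$. Then both $Z$ and $Z\cup\{e\}$ are tight in $M$. Hence there are a least tight set $Z^-$ and a greatest tight set $Z^+$, and
$$Z^-\subseteq X\cup Y,\qquad E\setminus Z^+\subseteq X\cup Y.$$

*Graphic restrictions.* Let $X^-=X\cap Z^-$, and let $D$ be the set contracted to obtain $P$. As $D$ avoids $Z^-$, the space $W=\operatorname{span}D\cap\operatorname{span}X^-$ has dimension at most $t$. No element of $X^-$ lies in $W$, since $P|X$ has no loops.

Choose a uniformly random linear map $\pi:\operatorname{span}X^-\to W$ that is the identity on $W$. Each element of $X^-$ lies in $\ker\pi$ with probability at least $p^{-t}$. Since $\ker\pi\cap\operatorname{span}D=0$, the matroids $M$ and $P$ agree on $X^-\cap\ker\pi$.

So $M$ has a restriction that is a subgraph of $K_h$ with at least $p^{-t}\big(\binom h2-t^2\big)$ edges. For large $h$, such a graph contains $K_{g,g}$ [18]. This gives $X_1\subseteq X\cap Z^-$ with $M|X_1\cong M(K_{g,g})$. Dually, there is $Y_1\subseteq Y\setminus Z^+$ with $M^*|Y_1\cong M(K_{g,g})$.

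*Linking.* The minimum of $\lambda(Z)$ over $X_1\subseteq Z\subseteq E\setminus Y_1$ is exactly $t$. Indeed, $Z^-$ attains $t$, and a set with a smaller value would be splitting by $(*)$, because $g^2>t^2$. By Fact 3, $t$ is the maximum over $D\subseteq E\setminus(X_1\cup Y_1)$ of
$$f(D)=r(X_1\cup D)+r(Y_1\cup D)-r(X_1\cup Y_1\cup D)-r(D).$$
This is the value of $\lambda(X_1)$ in the minor $P'=(M/D)|(X_1\cup Y_1)$.

By submodularity, $f$ does not decrease if we remove from $D$ an element spanned by $X_1$ and the rest of $D$. Nor does it decrease if we add an element not spanned by $X_1\cup D$. So we can choose a maximizer $D$ that is a basis of $(M/X_1)\setminus Y_1$. Then $P'|X_1=M|X_1$ and $P'/X_1=M/(E\setminus Y_1)$. Thus $P'$ is a $K_{g,g}$-pair of order $t$, and Lemma 6 applies. ∎

### A.4 Proof of Lemma 5

First suppose that $A$ is over $\mathbb F_p$ and $M(A)$ has no $M_0$ minor. Let $s=|I|+|J|$. Removing $I$ from $R$ and $J$ from $C$ lowers the rank by at most $s$. So we may assume that the four sets partition the labels. We prove by induction on $s$ that, for a large constant $c$,
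$$\operatorname{rank}A[R,C]\le c\max(1,s-2t).$$
If $s=0$, then $|R|\le1$ and the bound holds.

Suppose some $Z$ with $\lambda(Z)<t$ contains $s_1>2t$ labels of $I\cup J$ and omits $s_2>2t$ of them. Add to $I\cap Z$ a row basis of $A[I\setminus Z,C\cap Z]$. Add to $J\cap Z$ a column basis of $A[R\cap Z,J\setminus Z]$. The resulting sets distinguish the columns $C\cap Z$ and the rows $R\cap Z$. By (3), their total size is at most $s_1+t-1<s$. Treat the complement of $Z$ in the same way. Induction and (3) give
$$\operatorname{rank}A[R,C]\le c(s_1-t-1)+c(s_2-t-1)+t\le c(s-2t).$$

Now suppose that there is no such $Z$ and that the bound fails. Then $|R|,|C|>cs/(2t+1)$. Fix $h$ large enough for Lemma 8 and with $\binom h2>2p^{3t}$. If $c$ is large, Lemma 7 gives a $K_h$-pair with $X\subseteq C$ and $Y\subseteq R$.

Let $\lambda(Z)<t$. If $Z$ contains at most $2t$ labels of $I\cup J$, then $A[I,C\cap Z]$ has rank at most $3t$. Its columns are distinct, so $|X\cap Z|\le p^{3t}$. Otherwise the complement of $Z$ contains at most $2t$ such labels, and likewise $|Y\setminus Z|\le p^{3t}$. In neither case does $Z$ split the pair. Lemma 8 now gives an $M_0$ minor, a contradiction.

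Finally, let $A$ be real and $q$-regular. If $x\ne0$ is an entry of a tableau, then $1/x$ is an entry of another, so $|x|\le q$. Hence at most $2q^2+1$ values occur as entries.

Choose a prime $p>(2q^2+1)^2+1$. Reduction modulo $p$ is injective on these values, so it commutes with pivots on single entries. It therefore preserves the ranks of submatrices, as well as distinctness. The reduced matroid has no $U_{2,p+1}$ minor, since that would require a two-row submatrix of a tableau with $p-1$ distinct columns. The case already proved applies, as it did not use the self-duality of $M_0$. ∎

## B Elimination

In Appendices B and C, $N$ is a sufficiently large upper bound on all dimensions, and
$$k=\big\lceil 2^{\sqrt{\log N\log\log N}}\big\rceil .$$
The notation $\widehat O$ hides a factor $k^{O(1)}$. We will use the estimate
$$(\log N)^{O(\log N/\log k)}=k^{O(1)}.\tag{5}$$
There are $N^{O(1)}$ randomized steps. Each can be made to fail with arbitrarily small inverse-polynomial probability, so we assume that all succeed. All matrices we compress or eliminate lie in a fixed tame class.

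### B.1 Two sampling routines

**Lemma 9.** *Let $D$ be any $a\times b$ matrix. With $O(u\log^2N)$ products and $O((a+b)u\log^2N)$ further time, we can explicitly recover a set of columns that includes all columns with at most $u$ nonzero entries.*

*Proof.* Assign the rows randomly to $2u$ buckets. For each bucket, multiply $D$ on the left by its indicator vector, by the indicator of its rows whose index has $j$th bit $1$, for each $j$, and by $O(\log N)$ random $0/1$ vectors supported on it.

If a column has exactly one nonzero entry in a bucket, the indicators reveal its value and position. The random vectors reject incorrect candidates. Each nonzero entry of a $u$-sparse column is alone in its bucket with probability at least $1/2$. Repeat $O(\log N)$ times, and use a final fingerprint to check which columns are complete. ∎

**Lemma 10.** *If $\operatorname{rank}B\le\rho$, a skeleton of $B$ can be found from the skeletons of $O(\log^2N)$ submatrices, each with at most $5\rho$ rows and $5\rho$ columns. The reduction uses $O(\log^3N)$ products with $B$, with the inverses found, and with their transposes.*

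*Proof.* Maintain a nonsingular submatrix $B[I,J]$, initially empty. The columns outside the span of $J$ are the nonzero columns of $B-B[:,J]B[I,J]^{-1}B[I,:]$, so fingerprints identify them. Sample $4\rho$ of them uniformly with replacement. Replace $B[I,J]$ by a skeleton of the columns in $J$ and the sample.

The probability that the $j$th sampled column enlarges the span is nonincreasing in $j$, and these probabilities sum to at most $\rho$. So the expected fraction of the outside columns that remain outside is at most $1/4$. Thus $O(\log N)$ rounds suffice.

Each round needs a skeleton of a matrix with at most $5\rho$ columns. Find it by applying the same procedure to its rows. ∎

### B.2 Proof of Theorem 4

We use two mutually recursive procedures.

**Compress** takes product access to an $a\times b$ matrix $A$ and returns a program for it. After transposing, assume $a\le b$. If $a\le k^4$, read all the rows. Otherwise do the following.

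1. Sample $s=\lceil a/k^3\rceil$ rows $I$ and $s$ columns $J$, uniformly with replacement. Let $R$ contain one row from each class of rows that agree on $J$. Let $C$ contain one column from each class of columns that agree on $I$. Let $P$ and $Q$ be the $0/1$ matrices that copy these representatives to their classes. With $B=A[R,C]$, write
$$A=D_1+PD_2+PBQ,\qquad D_1=A-PA[R,:],\qquad D_2=A[R,:]-BQ.\tag{6}$$
2. Apply Lemma 9 to $D_1$ and $D_2$, with $u=\Theta(k^4\log N)$. Let $H$ be the set of columns on which either recovery is incomplete.
3. By Lemma 5, $B$ has rank at most $\rho=c(2s+1)\le a/(5k^2)$. Find a skeleton $B[I',J']$ by Lemma 10. Obtain each small skeleton by running Compress and then Eliminate.
4. Compress $A[:,H]$, $B[:,J']$ and $B[I',:]$. Return the program that uses $A[:,H]$ on the columns in $H$, and uses (6) and (2) on the other columns.

Two rows that agree on $J$ differ in $O(b\log N/s)$ positions, by a union bound over the pairs. So $D_1$ has $O(bk^3\log N)$ nonzero entries. Similarly, each column of $D_2$ has $O(k^3\log N)$ nonzero entries. For a suitable constant in $u$, we therefore have $|H|\le b/k$.

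**Eliminate** takes the output of Compress for a matrix with at most $n$ rows and $n$ columns, and returns a skeleton. If $n\le k^2$, it uses ordinary Gaussian elimination. Otherwise it divides the rows into $k$ groups of size at most $\lceil n/k\rceil$ and processes each group as follows.

1. In the current tableau, take the block formed by the group and the original columns that have not yet been pivoted. Find its skeleton by Lemma 10, again using Compress and Eliminate for the small skeletons.
2. Pivot on this skeleton. Formula (1) gives product access to the new tableau. Compress it.

After a group is processed, its unpivoted rows vanish on all unpivoted columns, and later pivots preserve this. So the union of the pivots is a maximal nonsingular submatrix. Its inverse is a block of the final tableau.

*Program size and number of products.* Every recursive Compress call listed in Compress is on a submatrix with at most $ab/k$ entries. This recursion has depth at most $2\log N/\log k$.

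The returned program consists of $(a+b)k^{O(1)}$ instructions and four programs for such smaller matrices. The fourth is the inverse, which is either small and explicit or a restriction of an output of Compress. By (5), the total size is $\widehat O(a+b)$.

Compress uses $k^{O(1)}$ products itself and makes at most $\ell=O(\log^2N)$ such recursive calls. Eliminate never accesses the original matrix. By (5), the total number of products is $k^{O(1)}$.

*Running time.* Let $T_C(a,b)$ be the time of Compress, excluding products with its input. Let $T_E(n)$ be the time of Eliminate. The preceding bounds give a $\Lambda=k^{O(1)}$ such that
$$T_C(a,b)\le\tfrac12\Lambda(a+b)+\ell\max T_C(a',b')+\ell\,T_E(a/k^2),$$
$$T_E(n)\le\Lambda n+k\,T_C(n,n)+k\ell\big(T_C(n',n')+T_E(n')\big).$$
Here $a'+b'\le a+b$, $a'b'\le ab/k$, and $n'=6n/k$. Define $\eta$ by $k^\eta=\log^5N$, so that $N^\eta\le k^5$. We claim that
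$$T_C(a,b)\le\Lambda(a+b)(ab)^\eta,\qquad T_E(n)\le4k\Lambda n^{1+2\eta}.$$
Use induction on the number of entries, treating Compress first at each size. In the first recurrence, the last two terms are fractions $\ell k^{-\eta}$ and $O(\ell/k)$ of the claimed bound, and both fractions tend to zero. In the second, the first two terms total at most $3k\Lambda n^{1+2\eta}$. The last term is a fraction $O(\ell k^{-2\eta})$ of the claimed bound.

This proves the claim. Running Compress and then Eliminate proves Theorem 4. ∎

In particular, given a program of size $\widehat O(n)$, we can pivot on any given nonsingular submatrix and compress the result in $\widehat O(n)$ time.

### B.3 Sorted tableaux

Given an order on the labels, call a tableau $T$ **sorted** if $T_{ij}\ne0$ implies that $i$ precedes $j$.

**Lemma 11.** *Given a program of size $\widehat O(n)$ for a tame matrix with $n$ labels, we can compute one for a sorted tableau in $\widehat O(n)$ time.*

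*Proof.* Let $H$ be the later half of the labels. Pivot on a skeleton of the block with rows in $H$ and columns outside $H$. In the new tableau, the block with rows in $H$ and columns outside $H$ is zero. By (1), pivots within either diagonal block preserve this zero block and the other diagonal block.

Compress the two diagonal blocks and recurse on them, recording only which labels end up as rows. Each of the $O(\log n)$ levels takes $\widehat O(n)$ time. A final pivot of the original matrix gives the tableau with the recorded rows. ∎

The **low** of a nonzero vector is its last nonzero position.

**Lemma 12.** *For a tame matrix $A$ given as in Lemma 11, we can compute in $\widehat O(n)$ time a tame $T$ with $V(T)=\operatorname{im}A$, as well as the set of lows of $\operatorname{im}A$.*

*Proof.* Pivot on a skeleton, and let $T$ be the block $-A_{21}A_{11}^{-1}$ in (1). Once $T$ is sorted, the basis vector $(-Te_j,e_j)$ of $V(T)$ has low $j$. So the lows are the column labels. ∎

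**Corollary 13.** *Let $K$ be as in Theorem 1. The $d$th persistence barcode over $\mathbb R$ of any filtration of $K$ can be computed in $\widehat O(n)$ time.*

*Proof.* Let $A$ be $\partial_d$ or $\partial_{d+1}$, which are $q$-regular by Lemma 17. The persistence pairs are the pairs (low, column) obtained by adding multiples of earlier columns to later ones until the nonzero columns have distinct lows.

Let $C$ be the first half of the columns, and let $R$ be the set of lows of $\operatorname{im}A[:,C]$. Restriction to $R$ preserves lows in this space, so the pairs of $C$ are those of $A[R,C]$. Pivoting on a skeleton of $A[R,C]$ amounts to clearing the rows $R$ in the later columns. Their pairs are therefore those of the block of the new tableau with rows outside $R$ and columns outside $C$.

Compress both matrices and recurse. They have disjoint labels, so each of the $O(\log n)$ levels takes $\widehat O(n)$ time. ∎

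## C Projection Operators

A **rough projection** onto $V$ is a symmetric operator $Z$ with $\frac12\Pi_V\preceq Z\preceq\Pi_V$.

### C.1 Moving between spaces

Parts (i) and (ii) of the next lemma are standard. Part (iii) uses the device of [4, 6] for turning additive error into relative error. Part (iv) follows [21].

**Lemma 14.** *Let $Z$ be a rough projection onto $V$.*

*(i) An operator between $(1-\varepsilon)\Pi_V$ and $\Pi_V$ costs $O(\log(1/\varepsilon))$ uses of $Z$.*

*(ii) If $\|x\|\le\|Fx\|\le\kappa\|x\|$ for all $x\in V$, a rough projection onto $FV$ costs $O(\kappa)$ uses of $Z$, $F$ and $F^T$.*

*(iii) If $P$ maps into $V^\perp$, fixes $V^\perp$, and has norm $N^{O(1)}$, a rough projection onto $V^\perp$ costs $O(\log N)$ uses of $Z$, $P$ and $P^T$.*

*(iv) With $O(\log^2N)$ uses of $Z$, we can estimate all the numbers $\delta\in\{\tau_e,1-\tau_e\}$ by values in $[\delta,\,2\delta+1/N]$.*

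*Proof.* For (i), use $\mathrm{Id}-(\mathrm{Id}-Z)^j$ with $j=\lceil\log_2(1/\varepsilon)\rceil$.

For (ii), note that $\frac12\Pi_{FV}\preceq FZF^T\preceq\kappa^2\Pi_{FV}$. Apply a shifted Chebyshev polynomial of degree $O(\kappa)$ that vanishes at $0$ and maps $[\frac12,\kappa^2]$ into $[\frac12,1]$.

For (iii), let $Z'$ be the operator from (i), with $\varepsilon\|P\|^2\le1$. Then
$$P(\mathrm{Id}-Z')P^T=\Pi_{V^\perp}+P(\Pi_V-Z')P^T$$
lies between $\Pi_{V^\perp}$ and $2\Pi_{V^\perp}$. Halve it.

For (iv), the numbers $\tau_e$ and $1-\tau_e$ are the squared row norms of $\Pi_V$ and $\mathrm{Id}-\Pi_V$. By the Johnson–Lindenstrauss lemma, it suffices to apply $\Pi_V$ to $O(\log N)$ random sign vectors with inverse-polynomial accuracy. ∎

### C.2 Pushing leverage scores to zero and one

Let $V\subseteq\mathbb R^E$ with $|E|=n$. For $H\subseteq E$, let $D_H$ multiply the coordinates in $H$ by $k$. Let $\tau_e$ be the leverage scores of $D_HV$. The **defect** $\delta_e$ is $1-\tau_e$ if $e\in H$, and $\tau_e$ otherwise.

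**Lemma 15.** *For any subspace $V$, we can find $H$ with $\sum_e\delta_e=O(n/k)$, using a rough projection onto $V$ at most $k^{O(1)}$ times and $\widehat O(n)$ further time.*

*Proof.* Let $A$ have orthonormal columns spanning $V$. The potential
$$\Phi(H)=\ln\det(A^TD_H^2A)-|H|\ln k$$
lies in $[-n\ln k,\,2n\ln k]$.

Start with $H=\emptyset$. In each round, estimate the defects by Lemma 14(ii) and (iv). Call $e$ *bad* if its estimate is at least $100/k$, which implies $\delta_e\ge49/k$. If at most $n/k$ coordinates are bad, stop. The total defect is then at most $101n/k$.

Otherwise, $H$ or its complement contains at least $n/(2k)$ bad coordinates. Select each of these independently with probability $k^{-3}$, and move the selected set $S$ to the other side.

Let $Q=\Pi_{D_HV}$ if $S$ enters $H$, and let $Q=\mathrm{Id}-\Pi_{D_HV}$ if $S$ leaves $H$. Put $\theta=k^2-1$. In both cases $Q$ is an orthogonal projection with $Q_{ee}=\delta_e$ for $e\in S$. By the matrix determinant lemma, $\Phi$ changes by
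$$\ln\det(\mathrm{Id}+\theta Q[S,S])-|S|\ln k=\sum_{e\in S}(\ln\pi_e-\ln k),$$
where the $\pi_e$ are the successive pivot entries of Gaussian elimination on $\mathrm{Id}+\theta Q[S,S]$. Since this matrix is at least $\mathrm{Id}$,
$$\pi_e\ge1\qquad\text{and}\qquad\pi_e\ge\theta\delta_e-\theta^2\sum_{f\in S\setminus\{e\}}Q_{ef}^2 .$$

We have $\sum_fQ_{ef}^2=\delta_e$. Given $e\in S$, the subtracted term therefore has expectation at most $\theta\delta_e/k$. By Markov's inequality, $\pi_e\ge\theta\delta_e/2\ge20k$ with probability at least $1-2/k$. So a selected coordinate contributes at least
$$(1-2/k)\ln(20k)-\ln k\ge1$$
in expectation.

Each round thus raises $\Phi$ by at least $n/(2k^4)$ in expectation, and the expected number of rounds is at most $6k^4\ln k$. Restart whenever twice this number is exceeded. Then $O(\log N)$ attempts suffice. ∎

### C.3 The projection operator

A **weighted space** is a space $D\cdot V(T)$, where $D$ is positive diagonal and $T$ is $q$-regular. If it has $n$ coordinates, we store $T$ as a program of size $\widehat O(n)$. Its orthogonal complement $D^{-1}V(-T^T)$ is also a weighted space.

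Sort $T$ by increasing weight, using Lemma 11. The space then takes the form
$$\{(-\overline Tx,x)\},\qquad \overline T_{ij}=D_{ii}T_{ij}/D_{jj},\qquad |\overline T_{ij}|\le q.\tag{7}$$
The map $(y,x)\mapsto(-\overline Tx,x)$ is a projection onto it of norm $O(n)$, as Lemma 14(iii) requires.

**Lemma 16.** *For a weighted space $V$ with $n$ coordinates, a rough projection can be constructed and applied in $\widehat O(n)$ time.*

*Proof.* If $n\le k^2$, compute $\Pi_V$ explicitly. Otherwise, suppose for the moment that some rough projection onto $V$ is available. We use it to construct a new one that does not call the old one. We refer to this as a *rebuild*.

1. Find $H$ by Lemma 15, and let $V_1=D_HV$. Since leverage scores sum to the dimension, $|H|\le\dim V+O(n/k)$.
2. Apply Fact 1 to $V_1$, keeping all of $H$ and sampling the other coordinates by their estimated scores. This gives a space $V_2$ of dimension $\dim V$ on $\dim V+O(n\log N/k)$ coordinates. Hence $\dim V_2^\perp=O(n\log N/k)$.
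3. Apply Fact 1 to $V_2^\perp$, again with estimated scores. This gives a space $V_3$ on $n'=O(n\log^2N/k)$ coordinates.
4. Compress a tableau for $V_3$, and recursively construct a rough projection onto $V_3$.

We must check that sampling produces a weighted space and can be inverted quickly. Sort the tableau with the discarded labels first. If a discarded label were a column, its basis vector would be supported on discarded labels. This is impossible, since sampling is injective on the space. So all discarded labels are rows. Deleting them gives a tableau for the sampled space, and the full tableau recovers the discarded coordinates.

Lemma 14(ii) therefore moves rough projections across either sampling step, in both directions, with $O(1)$ calls. In particular, the estimates in step 3 are available.

The new operator is obtained along the chain
$$V_3\to V_2^\perp\to V_2\to V_1\to V.$$
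By Lemma 14, these steps use $O(1)$, $O(\log N)$, $O(1)$ and $O(k)$ calls, respectively. The time to apply the operator satisfies
$$T_A(n)\le\widehat O(n)+O(k\log N)\,T_A(n').$$
The total size of the subproblems grows by a factor $O(\log^3N)$ per level, and there are $O(\log N/\log k)$ levels. By (5), $T_A(n)=\widehat O(n)$.

It remains to supply the initial rough projection. Using (7), let
$$V^{(j)}=\{(-2^{-j}\overline Tx,x)\},$$
so that $V^{(0)}=V$. For $j=\lceil\log_2(qn)\rceil$, the map $x\mapsto(-2^{-j}\overline Tx,x)$ changes norms by a factor of at most $2$. Lemma 14(ii), applied to the identity operator, gives a rough projection onto this $V^{(j)}$.

Now decrease $j$ one step at a time. Lemma 14(ii) turns the operator for $V^{(j+1)}$ into one for $V^{(j)}$ with $O(1)$ calls, and we then rebuild. There are $O(\log N)$ rebuilds, so the construction time satisfies
$$T_B(n)\le\widehat O(n)+O(\log N)\,T_B(n').$$
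Since $n'\log N=o(n)$, this gives $T_B(n)=\widehat O(n)$. ∎

## D Laplacian Solvers

We first connect torsion to pivots. The case $q=1$ is in [9].

**Lemma 17.** *If $K$ has $d$-torsion bounded by $q$, then $\partial_{d+1}$ is $q$-regular.*

*Proof.* Let $\partial_{d+1}[F,S]$ be nonsingular. Let $L$ be the $d$-skeleton together with the simplices $S$, and let $L_0$ be the $d$-skeleton without the simplices $F$. Then $H_d(L,L_0;\mathbb Z)$ is the cokernel of $\partial_{d+1}[F,S]$, which is finite. Since $q$ annihilates it, $q\,\partial_{d+1}[F,S]^{-1}$ is integral. Now apply (1). ∎

The next lemma is a form of [3, Lemma 4.1].

**Lemma 18.** *Suppose $BUy=y$ for all $y\in\operatorname{im}B$. Let $\Pi_1$ and $\Pi_2$ project onto $\operatorname{im}B$ and $\operatorname{im}B^T$, and suppose $(1-\delta)\Pi_i\preceq\widetilde\Pi_i\preceq\Pi_i$. If $\kappa=\|B\|\|B^+\|$ and $\delta\kappa\le1$, then $\widetilde\Pi_1U^T\widetilde\Pi_2U\widetilde\Pi_1$ lies between $(1-3\delta\kappa)(BB^T)^+$ and $(1+3\delta\kappa)(BB^T)^+$.*

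*Proof.* We have $\Pi_2U\Pi_1=B^+$. So the quadratic form at $x$ lies between $1-\delta$ and $1$ times $\|B^+\widetilde\Pi_1x\|^2$. Moreover,
$$\|B^+\widetilde\Pi_1x-B^+x\|\le\delta\|B^+\|\|\Pi_1x\|\le\delta\kappa\|B^+x\|.$$
Finally, $\|B^+x\|^2=x^T(BB^T)^+x$. ∎

Taking $\delta=\varepsilon/(6\kappa)$ and rescaling gives an operator between $(1-\varepsilon)(BB^T)^+$ and $(BB^T)^+$.

**Proof of Theorem 2.** Compress $A$. By Lemma 12, $\operatorname{im}B=D_1\operatorname{im}A$ and $\operatorname{im}B^T=D_2\operatorname{im}A^T$ are weighted spaces. Lemma 16 and Lemma 14(i) give the required projections onto both. This proves part 1.

For part 2, find a skeleton $A[I,J]$. Let $U=D_2^{-1}A[I,J]^{-1}D_1^{-1}$, with the inverse padded by zeros. Then $BUy=y$ on $\operatorname{im}B$. The entries of $A$ and $A[I,J]^{-1}$ are at most $q$ in absolute value, so
$$\|B\|\|B^+\|\le\|B\|\|U\|\le wq^2n^2.$$
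Apply Lemma 18. ∎

**Proof of Theorem 1.** By Lemma 17, $\partial_{d+1}$ and $\partial_d^T$ are $q$-regular. They have $O(n\log n)$ nonzero entries. Apply Theorem 2 to both, with accuracy $\varepsilon/2$. Equation (4) gives the solver, and we set $\widetilde\Pi_{hr}=\mathrm{Id}-\widetilde\Pi_{bd}-\widetilde\Pi_{cbd}$. ∎

**Proof of Theorem 3.** Write $\partial_1,\partial_2$ for the boundary maps of $K$, and $\partial$ for the second boundary map of $X$. Theorem 2, applied to the $1$-regular matrix $\partial_1^T$, handles $(\partial_1^T\partial_1)^+$ and $\Pi_{cbd}$. It also gives an additive approximation of the projection $\Pi_{cyc}=\mathrm{Id}-\Pi_{cbd}$ onto the cycles. It remains to supply the three operators of Lemma 18 for $B=\partial_2$, and $\widetilde\Pi_{hr}$.

*The operators $U$ and $\widetilde\Pi_2$.* Let $S$ and $F$ be the triangles and edges removed in triangle-edge collapses of $X$. The edges outside $F$ form a spanning tree, so a cycle is determined by its entries on $F$. In the order of the collapses, $\partial[F,S]$ is triangular with diagonal entries $\pm1$. Let $K_2$ be the set of triangles of $K$, and define
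$$T=\partial[F,S]^{-1}\partial[F,K_2].$$
Products with $T$ and $T^T$ take $O(n)$ time, and $\ker T=\ker\partial_2$.

A column basis of $[\mathrm{Id}\mid T]$ corresponds to a set $S'$ of triangles with $\partial[F,S']$ nonsingular. The entries of its tableau are entries of $\partial[F,S']^{-1}\partial[F,:]$. The cokernel of $\partial[F,S']$ is the first homology of the subcomplex formed by the $1$-skeleton and $S'$, so $q$ annihilates it. Hence $T$ is $q$-regular.

Theorem 2 now gives the projection onto $\operatorname{im}T^T=\operatorname{im}\partial_2^T$. With a skeleton $T[I,J]$, the operator
$$Uy=T[I,J]^{-1}\big(\partial[F,S]^{-1}y_F\big)_I,$$
padded by zeros, satisfies $\partial_2Uy=y$ for every boundary $y$ of $K$.

*The harmonic projection.* Fix a spanning forest of $K$, and let $F'$ be the remaining edges. Let $Z$ map a chain to the unique cycle that agrees with it on $F'$, so that $\|Z\|\le n$. The row space $W\subseteq\mathbb R^{F'}$ of $(\mathrm{Id}-\partial_2U)Z$ has dimension $\beta$. A cycle is a boundary exactly when it is orthogonal to $W$.

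Apply the transpose of this matrix to random $0/1$ vectors, and run Gram–Schmidt until $O(\log n)$ consecutive vectors add nothing. This gives a matrix $G$ whose columns are an orthonormal basis of $W$, in $\widehat O((\beta+1)^2n)$ time.

The columns of $\Pi_{cyc}G$ span the harmonic space. For a unit vector $v\in W$,
$$\langle\Pi_{cyc}v,Zv\rangle=\langle v,Zv\rangle=1,$$
so the singular values of $\Pi_{cyc}G$ lie in $[1/n,1]$. Approximate $\Pi_{cyc}$ to accuracy $\delta/n^{O(1)}$, apply it to $G$, and orthonormalize. This gives $\widetilde\Pi_{hr}$, and also $\overline\Pi=\widetilde\Pi_{cyc}-\widetilde\Pi_{hr}$, within $\delta/n^2$ of $\Pi_{hr}$ and $\Pi_{bd}$ respectively.

*The boundary projection.* The operator $P=Z(\mathrm{Id}-GG^T)$ maps every chain to a boundary, fixes the boundaries, and has norm at most $n$. As in Lemma 14(iii), $P\overline\Pi P^T$ lies between $(1-\delta)\Pi_{bd}$ and $(1+\delta)\Pi_{bd}$. Rescaling gives $\widetilde\Pi_{bd}$, which serves as $\widetilde\Pi_1$.

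Finally, $\|\partial_2\|\|\partial_2^+\|\le\sqrt{3n/\lambda_{\min}}$. Lemma 18 with $\delta=\Theta(\varepsilon\sqrt{\lambda_{\min}/n})$, together with (4), gives the solver within the stated time. ∎
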